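\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\dR}{\mathbb R}
\newcommand{\dC}{\mathbb C}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[$\epsilon$-regularity far from the base point]{$\epsilon$-regularity for shrinking Ricci solitons far from the base point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ge-Jiang extended the $\epsilon$-regularity theorem of Cheeger-Tian from Einstein $4$-manifolds to shrinking Ricci solitons, at the price of a factor $1+d(p,x)^2$ in the curvature bound. We show that the estimate without this factor is false. We construct smooth complete $4$-dimensional gradient shrinking solitons containing unit balls on which the $L^2$ curvature tends to zero, while the curvature at the center grows almost linearly in $d(p,x)$. The estimate fails even if the average $L^2$ curvature is small as well. In the positive direction we prove, with a universal $\epsilon$, that the distance factor can be replaced by a fixed negative power of the volume ratio of the ball, or of the Gaussian density of the soliton.
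\end{abstract}

\maketitle

\section{Introduction}
Cheeger-Tian \cite{CT} found universal constants $\epsilon$ and $C$ such that every Einstein $4$-manifold with Einstein constant in $[-3,3]$, however collapsed, satisfies
\begin{align}\label{e:CT}
\int_{B_r(x)}|\Rm|^2\le\epsilon,\quad r\le 1\qquad\Longrightarrow\qquad \sup_{B_{r/2}(x)}|\Rm|\le Cr^{-2}.
\end{align}
They conjectured an extension to shrinking Ricci solitons. In this paper a \emph{shrinker} is a smooth, connected, complete $4$-manifold $(M,g)$ with a function $f$ such that
\begin{align*}
\Ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f.
\end{align*}
We write $p$ for a minimum point of $f$ and $\Theta=(4\pi)^{-2}\int_Me^{-f}$ for the Gaussian density. Huang \cite{Hu} proved \eqref{e:CT} on shrinkers with both constants depending on $d(p,x)$. Ge-Jiang \cite{GJ} made $\epsilon$ universal.

\begin{theorem}[Ge-Jiang]\label{t:GJ}
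For universal $\epsilon$ and $C$, every ball of radius $r\le1$ in a shrinker with $\int_{B_r(x)}|\Rm|^2\le\epsilon$ satisfies $\sup_{B_{r/2}(x)}|\Rm|\le C(1+d(p,x)^2)r^{-2}$.
\end{theorem}

The question left open is whether \eqref{e:CT} holds on shrinkers as it stands. Later work brings in either the entropy or the scalar curvature. Li-Wang \cite{LW} carried Bamler's theory \cite{Ba} over to shrinkers, and Wang-Wang \cite{WW} derived $\epsilon$-regularity theorems from the compactness theory of noncollapsed shrinkers; see also \cite{HM}. Li-Qu-Song-Wu \cite{LQSW} proved \eqref{e:CT} for Ricci flows with bounded scalar curvature.

Our first result improves Theorem \ref{t:GJ} to an estimate which does not deteriorate with the distance.

\begin{theorem}[$\epsilon$-regularity]\label{t:reg}
There are universal $\epsilon$ and $C$ with the following property. Let $B_r(x)$ be a ball in a shrinker with $r\le1$, and put
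$$E=\int_{B_r(x)}|\Rm|^2,\qquad v=\max\{\Theta,\ r^{-4}\Vol(B_r(x))\}.$$
If $E\le\epsilon$, then
\begin{align}\label{e:reg}
\sup_{B_{r/2}(x)}|\Rm|\le Cr^{-2}\min\big\{1+r^2d(p,x)^2,\ v^{-52}\big\}.
\end{align}
For arbitrary $E$ we have $\sup_{B_{r/2}(x)}R\le C(1+E)^4v^{-52}r^{-2}$.
\end{theorem}

Our main result says that the minimum in \eqref{e:reg} cannot be dropped. Thus \eqref{e:CT} is false for shrinkers, whatever the constants.

\begin{theorem}[Counterexamples]\label{t:ex}
For every $\theta\in(0,1)$ there is a sequence of shrinkers $(M_n,g_n,f_n,p_n)$, each of bounded curvature, with the following properties.
\begin{enumerate}
\item There are points $x_n$ such that $\int_{B_1(x_n)}|\Rm|^2\to0$, $R(x_n)\to\infty$ and
$$R(x_n)\ge\Big(d(p_n,x_n)+\Vol(B_1(x_n))^{-1}\Big)^{\theta}.$$
\item There are balls $B_n=B_{r_n}(x_n')$ with $r_n\to0$ such that
$$\int_{B_n}|\Rm|^2\to0,\qquad \frac{r_n^4}{\Vol(B_n)}\int_{B_n}|\Rm|^2\to0,\qquad r_n^2R(x_n')\to\infty.$$
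\end{enumerate}
\end{theorem}

\begin{remark}
By (1), polynomial dependence is necessary in both entries of the minimum in \eqref{e:reg}. By (2), Anderson's $\epsilon$-regularity for the average energy \cite{An} also fails on shrinkers. So the bound on $r|\nabla f|$ in \cite[Lemma 3.1]{GJ} cannot be omitted.
\end{remark}

\begin{remark}
The examples contain a tiny Taub-NUT bubble far from $p$. The field $\nabla f$ sweeps its curvature downstream into a thin wake, which has large curvature and little energy. This happens on an explicit orbifold soliton whose only singular point is $p$. We remove that point by gluing in a Gibbons-Hawking space with its centers on a circle. The gluing is obstructed, and we cancel the obstruction by inserting a small Riemannian Kerr metric on the axis of the circle.
\end{remark}

\begin{remark}
The orbifold comes from the orthotoric ansatz \cite{ACG}, which was applied to solitons in \cite{LT,AC}; see \cite{TC} for explicit shrinkers on weighted blow-ups of $\dC^2$. The Ricci flat pieces are those of \cite{GH1,GH2,Su}. The obstruction is of the kind found in \cite{Bi,DO}, and the tensor which detects it appears in \cite{BH}. Our linear estimate follows the blow-up method used for collapsing gluings in \cite{Fo,HSVZ}, and treats the drift as in \cite{CS}.
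\end{remark}

\subsection*{Organization of the paper}
Section \ref{s:pre} collects the facts we need on shrinkers and on Ricci flat metrics. Theorem \ref{t:reg} is proved in Section \ref{s:reg}, and Theorem \ref{t:ex} in Section \ref{s:ex}. These two sections are independent. Section \ref{s:disc} records what remains open.

\section{Preliminaries}\label{s:pre}
This section contains the quoted results and one Liouville lemma. We write $A\asymp B$ if $C^{-1}B\le A\le CB$.

\subsection{Shrinking Ricci solitons}
On a shrinker $\Delta f=2-R$, and by \cite{Ch,CZ,HM}
\begin{align}\label{e:f}
0\le R\le f,\qquad \tfrac14(d(p,\cdot)-20)_+^2\le f\le\tfrac14(d(p,\cdot)+\sqrt8)^2.
\end{align}
If $\phi_\tau$ is the flow of $\nabla f$, then $g(t)=(1-t)\phi_{-\log(1-t)}^*g$ is a Ricci flow. Let $\mathcal N_x(r^2)$ be its pointed Nash entropy based at $(x,0)$.

\begin{theorem}[{\cite[Theorems 1.1, 1.2, 1.6 and Section 3]{LW}}]\label{t:LW}
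\
\begin{enumerate}
\item $\mathcal N_x(r^2)\in[\log\Theta,0]$ is nonincreasing in $r$ and $\sqrt2/r$-Lipschitz in $x$.
\item $\Vol(B_r(x))\le Ce^{\mathcal N_x(r^2)}r^4$. If $R\le r^{-2}$ on $B_r(x)$, then $\Vol(B_r(x))\ge ce^{\mathcal N_x(r^2)}r^4$.
\item If $r\le1$, $\Vol(B_r(x))\ge\alpha r^4$ and $|\Rm|\le(\alpha r)^{-2}$ on $B_r(x)$, then $|\Rm|\le(c_\alpha r)^{-2}$ on $B_{(1-\alpha)r}(x)$ for $|t|\le(c_\alpha r)^2$. Here $c_\alpha>0$ depends only on $\alpha$.
\end{enumerate}
\end{theorem}

We use Theorem \ref{t:GJ} in its local form. Applying \cite[Theorem 3.3 and Proposition 3.5]{GJ} at the radius $\min\{r,(1+\sqrt{f(y)})^{-1}\}$ gives
\begin{align}\label{e:GJ}
\int_{B_r(y)}|\Rm|^2\le\epsilon,\quad r\le1\qquad\Longrightarrow\qquad|\Rm|(y)\le C(r^{-2}+f(y)).
\end{align}

\begin{theorem}[Naber \cite{Na}]\label{t:Na}
Let $g$ be complete with bounded curvature. If $\Ric+\frac12\cL_Xg=\frac12g$ for a complete vector field $X$, then $g$ is a gradient shrinking soliton.
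\end{theorem}

\subsection{Ricci flat metrics}
Let $g$ be Ricci flat, with Lichnerowicz Laplacian $L=\Delta+2\Rm$. Put $\mathcal BH=\dv H-\frac12d\operatorname{tr}H$. Then
$$\Ric'(H)=-\tfrac12LH+\tfrac12\cL_{\mathcal BH}g,\qquad L(\cL_Zg)=\cL_{\Delta Z}g.$$
If $\kappa$ is the trace-free Hessian of a function with constant Laplacian, then $\dv\kappa=0$ and $L\kappa=0$. Hence
\begin{align}\label{e:green}
\int_D\langle\Ric'(H),\kappa\rangle=\int_{\partial D}\Big(\tfrac12\langle H,\nabla_\nu\kappa\rangle-\tfrac12\langle\nabla_\nu H,\kappa\rangle+\kappa(\mathcal BH,\nu)\Big).
\end{align}

\subsubsection{Gibbons-Hawking metrics}
Let $V>0$ be harmonic on a domain in $\dR^3$. Let $\vartheta$ be a connection form with $d\vartheta=*dV$ on a circle bundle with generator $\partial_\tau$. The metric $V\,dx^2+V^{-1}\vartheta^2$ is hyperk\"ahler, with parallel forms $\Omega_j=dx_j\wedge\vartheta+V{*dx_j}$. A $\partial_\tau$-invariant symmetric $2$-tensor can be written as
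$$h=h_0g+\sum_{j=1}^3\Omega_j\circ\beta_j,\qquad\beta_j=\alpha_j\wedge\vartheta-V{*\alpha_j}.$$
Here the $\alpha_j$ are $1$-forms on the base, and $|h|\asymp|h_0|+\sum|\alpha_j|_{\dR^3}$. The operator $-L$ acts as the Hodge Laplacian on $h_0$ and on the anti-self-dual forms $\beta_j$. So for compactly supported $h$,
\begin{align}\label{e:pos}
-\int\langle Lh,h\rangle\asymp\int\Big(|dh_0|^2+\sum|d\beta_j|^2\Big).
\end{align}
Differentiating $\beta_j$ shows that
\begin{align}\label{e:closed}
d\beta_j=0\quad\Longleftrightarrow\quad d\alpha_j=0\ \text{ and }\ \dv(V^2\alpha_j)=0.
\end{align}
For $h=\nabla^2x_j$ the form $\alpha_j$ is a nonzero constant multiple of $d(1/V)$, and the other components vanish. Taub-NUT is the case $V=1+\frac1{2|x|}$.

\subsubsection{Kerr metrics}
Put $\Sigma=r^2-e^2\cos^2\theta$ and $D=r^2-2mr-e^2$. The metric
$$g_\cK=\Sigma\Big(\frac{dr^2}D+d\theta^2\Big)+\frac D\Sigma(dT+e\sin^2\theta\,d\varphi)^2+\frac{\sin^2\theta}\Sigma\big((r^2-e^2)d\varphi-e\,dT\big)^2$$
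on $r\ge r_+=m+\sqrt{m^2+e^2}$ is Ricci flat. It is smooth on $\dR^2\times S^2$ under the identification \cite{GH2}
\begin{align}\label{e:kerrid}
(T,\varphi)\sim\Big(T+\cT,\ \varphi+\frac{2\pi e}{\sqrt{m^2+e^2}}\Big),\qquad\cT=\frac{4\pi mr_+}{\sqrt{m^2+e^2}}.
\end{align}
Let $u\in\dR^3$ have polar coordinates $(r-m,\theta,\varphi)$. Then $u_3=(r-m)\cos\theta$ is harmonic. Uniformly for $|e|\le m$, and with the corresponding bounds on derivatives,
\begin{align}\label{e:kerr}
g_\cK=du^2+dT^2+\frac{2m}{|u|}(du^2-dT^2)+O(m^2|u|^{-2}).
\end{align}
The case $e=0$ is the Schwarzschild metric.

\begin{lemma}\label{l:ker}
Suppose that $Lh=0$ and that $|h|$ decays like a negative power of the distance.
\begin{enumerate}
\item On Taub-NUT, if $h$ is $\partial_\tau$-invariant, then it is a linear combination of the $\nabla^2x_j$.
\item On Schwarzschild, if $h$ is invariant under $\partial_T$, $\partial_\varphi$ and $(T,\varphi)\mapsto(-T,-\varphi)$, then it is a multiple of $\nabla^2u_3$.
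\end{enumerate}
\end{lemma}

\begin{proof}
Write $r$ for the radial coordinate. In both cases $\Delta|h|\ge-Cr^{-3}|h|$ and $\Delta r^{-3/4}\le-cr^{-11/4}$ for large $r$. Hence $|\nabla^jh|=O(r^{-3/4-j})$.

(1) Apply \eqref{e:pos} to cutoffs of $h$. We get $h_0=0$ and $d\beta_j=0$. By \eqref{e:closed}, $\alpha_j=d\psi$ with $V\psi$ harmonic on $\dR^3\setminus\{0\}$. The function $\psi$ is bounded near $0$ and sublinear at infinity. So $V\psi=c+c'/|x|$, and $\alpha_j$ is a multiple of $d(1/V)$.

(2) This is the linear form of the classical uniqueness argument in Weyl coordinates. Take $m=1$. The trace and divergence of $h$ are harmonic and decay, so they vanish, and $\Ric'(h)=0$. By symmetry $h$ has no components mixing $(r,\theta)$ with $(T,\varphi)$.

The function $\psi=h_{T\varphi}/g_{\varphi\varphi}$ satisfies $\dv(g_{\varphi\varphi}g_{TT}^{-1}\nabla\psi)=0$. Multiply by $\psi$ and integrate. Since $\psi/g_{TT}$ is smooth, there are no boundary terms at the fixed sets of $\partial_T$ and $\partial_\varphi$. The term at infinity is $O(r^{-1/2})$. So $\psi=0$.

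Thus $h$ is tangent to the metrics $g_B+e^{2U}dT^2+\varrho^2e^{-2U}d\varphi^2$, with $g_B$ a metric on the orbit space. For these, the Einstein equations say the following. The function $\varrho$ is $g_B$-harmonic, with a conjugate $z$. The function $U(\varrho,z)$ is an axisymmetric harmonic function on $\dR^3$. Finally, $U$ determines the conformal factor of $g_B$ up to a constant. For Schwarzschild, $\varrho=\sqrt{r^2-2r}\sin\theta$, $z=u_3$, and $U$ is the potential of a uniform rod joining the poles $(0,\pm1)$.

Let $\dot\varrho,\dot z,\dot U$ be the variations under $h$. We have $|\dot\varrho|\le C\varrho|h|$ and $\varrho\le r|d\varrho|_g$. So the Euclidean gradients of $\dot\varrho$ and $\dot z$ in the half plane are at most $C(|h|+r|\nabla h|)\le Cr^{-3/4}$. Choose constants $c,c'$ so that
$$Z=(\dot\varrho-c\varrho)\partial_\varrho+(\dot z-cz-c')\partial_z$$
vanishes at both poles. Then $|Z|_g$ is locally bounded. The tensor
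$$h'=h-\cL_Zg-2c(g-e^{2U}dT^2)$$
solves the linearized equations and fixes $\varrho$ and $dz$. It varies $U$ by $\dot U-ZU$, which is therefore harmonic off the axis. This function tends to zero at infinity. It is bounded, because $\varrho\,\partial_\varrho U$ is bounded and $|\partial_zU|$ is at most the inverse distance to the poles. So it vanishes, and $h'$ is a constant multiple of $g_B$. Since $h'\to0$ at infinity, $h'=0$.

On $\{r=2\}$ the function $|\nabla e^U|^2$ has the same value for all smooth invariant metrics. Its variation there vanishes for $h$ and for $\cL_Zg$, which forces $c=0$. So $h=\cL_Zg$, with $\Delta Z=0$ off a set of codimension two. Being locally bounded, $Z$ is smooth. It is $O(r^{1/4})$, so its Cartesian components have Euclidean Laplacian $O(r^{-11/4})$ and converge at infinity. By symmetry the limit is $c''\partial_{u_3}$. The maximum principle gives $Z=c''\nabla u_3$.
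\end{proof}

\section{$\epsilon$-regularity theorem of shrinking Ricci solitons}\label{s:reg}
In this section we prove Theorem \ref{t:reg}. Fix $B_r(x)$. Since $v\le C$, we may replace $v$ by $\min\{v,1\}$. For $s\le r$, call a point $z\in B_r(x)$ \emph{$s$-regular} if $|\Rm|\le s^{-2}$ on $B_s(z)$.

\subsection{$\epsilon$-regularity with $\epsilon$ depending on the volume}
We first track the dependence on $v$ in Theorem \ref{t:LW}.

\begin{lemma}\label{l:reg}
\
\begin{enumerate}
\item If $z$ is $s$-regular, then $|\Rm|(\phi_\tau z)\le C(vs)^{-2}$ for $|\tau|\le c(vs)^2$.
\item If $B_{4s}(z)\subset B_r(x)$ and $\int_{B_{4s}(z)}|\Rm|^2\le c_0v^{12}$, then $z$ is $s$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Theorem \ref{t:LW}(1),(2) give $\Vol(B_{cs}(z))\ge c'vs^4$. By \cite{CGT} the injectivity radius at $z$ is at least $cvs$. So Theorem \ref{t:LW}(3) applies at the radius $cvs$ with a universal $\alpha$. This proves (1). By Shi's estimate \cite{Shi} it also gives $|\nabla\Rm|(z)\le C(vs)^{-3}$.

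(2) Suppose $z$ is not $s$-regular, and let $z'$ maximize $|\Rm|\,(4s-d(z,\cdot))^2$ on $B_{4s}(z)$. Put $s'=|\Rm|(z')^{-1/2}$. Then $|\Rm|\le4s'^{-2}$ on $B_{s'}(z')\subset B_{4s}(z)$. By the gradient bound, $|\Rm|\ge\frac12s'^{-2}$ on $B_{cv^3s'}(z')$. This radius is below the injectivity radius, so the ball carries energy at least $cv^{12}$.
\end{proof}

\subsection{Proving Theorem \ref{t:reg}}
The first bound in \eqref{e:reg} follows from \eqref{e:f} and \eqref{e:GJ}. For the others fix $y\in B_{r/2}(x)$, and put
$$\Lambda=1+\frac E{c_0v^{12}},\qquad s=\frac r{1000\Lambda},\qquad F=\sqrt{f(y)}.$$
By Lemma \ref{l:reg}(2), the points of $B_{r/4}(y)$ which are not $s$-regular are covered by at most $\Lambda$ balls of radius $8s$. Since $16\Lambda s<r/50$, there is a closed ball $B$ about $y$, of radius less than $r/50$, whose boundary points are all $s$-regular.

Suppose first that $F\ge C_1r(vs)^{-2}$ with $C_1$ large, and put $\tau_0=r/F$. On $B$ we have $|f-F^2|\le Fr/40$. For $z\in\partial B$ and $0\le\tau\le\tau_0$, Lemma \ref{l:reg}(1) gives
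$$\frac d{d\tau}f(\phi_\tau z)=(f-R)(\phi_\tau z)\ge\frac{F^2}2.$$
So $f\ge F^2+Fr/4$ on the boundary of $\phi_{\tau_0}(B)$. At a local minimum of $f$ one has $f=R=2-\Delta f\le2$, whereas $f>2$ on $\phi_{\tau_0}(B)$. Hence $f\ge F^2+Fr/4$ on all of $\phi_{\tau_0}(B)$, and in particular $\phi_{\tau_0}(y)\notin B$. The trajectory of $y$ therefore meets $\partial B$ by the time $\tau_0$. Lemma \ref{l:reg}(1), applied at that point with negative $\tau$, gives $r^2|\Rm|(y)\le C\Lambda^2v^{-2}$.

In the remaining case $r^2f(y)\le C\Lambda^4v^{-4}\le C(1+E)^4v^{-52}$. This bounds $R(y)$ by \eqref{e:f}. If $E\le\epsilon$, it bounds $|\Rm|(y)$ by \eqref{e:GJ}.\qed

\section{Examples}\label{s:ex}
In this section we prove Theorem \ref{t:ex}. Fix an integer $a\ge4$, let $n$ be a large integer, and put
$$N=n^a,\qquad k=nN.$$
Constants may depend on $a$ but not on $n$. Let $\Gamma\subset U(2)$ be generated by $\operatorname{diag}(e^{2\pi i/k},e^{2\pi i(1/n-1/k)})$. Let $G\supset\Gamma$ be generated by the circle $\operatorname{diag}(e^{i\tau},e^{-i\tau})$, by $\operatorname{diag}(1,e^{2\pi i/N})$, and by complex conjugation $\iota$. All spaces below carry an action of $G$, and the unknown tensors are $G$-invariant. Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix also a nonzero smooth $\chi_*\ge0$ supported in $(2,3)$.

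\subsection{An orbifold soliton with a wake}
In this subsection we construct the part of the example on which \eqref{e:CT} fails. For $J,\gamma>0$ put
$$A(\xi)=\xi(\xi+J),\qquad B(y)=y(J-y)-\gamma e^{-y}.$$
We choose $\gamma$ so that the concave function $B$ has a root $y_0$, where $|ny_0-1|\le\frac12$ and $|J-N|\le1$. Then $\gamma\asymp J/n$, and the other root is $y_1=J+O(e^{-N})$. On $\xi\ge0$, $y_0\le y\le y_1$ define
\begin{gather*}
s=\xi+y,\qquad f=J+\xi-y,\qquad\theta_1=dt_1-y\,dt_2,\qquad\theta_2=dt_1+\xi\,dt_2,\\
g_\cO=s\Big(\frac{d\xi^2}A+\frac{dy^2}B\Big)+\frac{A\theta_1^2+B\theta_2^2}s.
\end{gather*}
This is an orthotoric K\"ahler metric \cite{ACG}, with K\"ahler form $\Omega=d\xi\wedge\theta_1-dy\wedge\theta_2$. Its Ricci form is $-\frac12dd^c\log(AB)$, and $f$ is a Killing potential. Moreover
$$d^c(f-\log AB)=\frac{(A-A')\theta_1+(B+B')\theta_2}s=(f-2)dt_1+(J-\xi y)dt_2$$
is a primitive of $\Omega$. Therefore $\Ric+\nabla^2f=\frac12g_\cO$. On functions of $\xi$ and $y$,
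$$\Delta_f=\Delta-\nabla f=s^{-1}\big(\partial_\xi A\partial_\xi-A\partial_\xi+\partial_yB\partial_y+B\partial_y\big).$$
Thus $\Delta_ff=2-f$, and $|\nabla f|^2=|\nabla s|^2=(A+B)/s=f-R$ with
\begin{align}\label{e:R}
R=\gamma e^{-y}/s.
\end{align}
The Ricci form equals $\frac12d(R\theta_2)$, so the Ricci eigenvalues are $-\frac R{2s}$ and $\frac R2(1+\frac1s)$. By \cite{ACG}, $|W^-|$ is a constant multiple of
$$-\frac{A''+B''}{6s}+\frac{A'+B'}{s^2}-\frac{2(A+B)}{s^3}=R\Big(\frac16+\frac1s+\frac2{s^2}\Big).$$
With $\rho^2=s^2/(J(1+s))$ we obtain
\begin{align}\label{e:curv}
\rho^2|\Rm|\le\frac Cn\Big(1+\frac1s\Big)e^{-y},\qquad\rho^2|\Ric|\asymp\frac{e^{-y}}n.
\end{align}

The Killing fields which rotate with unit speed about $\xi=0$, $y=y_0$ and $y=y_1$ are, respectively,
$$E_0=\frac2J\partial_{t_2},\qquad E_+=\frac{2(y_0\partial_{t_1}+\partial_{t_2})}{B'(y_0)},\qquad E_1=\frac{2(y_1\partial_{t_1}+\partial_{t_2})}{|B'(y_1)|}.$$
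Divide the $(t_1,t_2)$-plane by the lattice spanned by $2\pi E_0$ and $2\pi E_+$, and call the completed space $\cO$. Let $q_\infty$ be the point $\xi=0$, $y=y_0$.

\begin{lemma}\label{l:O}
For suitable $y_0$ and $J$ the following hold.
\begin{enumerate}
\item $\cO$ is a complete orbifold with one singular point. It has a chart modeled on $\dC^2/\Gamma$ in which $g_\cO-|dz|^2$ and $f-|z|^2/4$ are $O(e^{-N/2})$, with all derivatives, on each fixed compact set.
\item $(\cO,Jy_0^{-2}g_\cO/4,q_\infty)$ converges smoothly to Taub-NUT. The limit of $G$ contains the whole torus.
\item $|\nabla\rho|+|\rho^2-\langle\nabla f,\nabla\rho^2\rangle|\le C$, and $|\nabla^j\Rm|+n|\nabla^j\Ric|\le C_j\rho^{-2-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $E_+=e_1E_1+e_0E_0$. We have $B'(y_0)=(1+y_0)(J-y_0)-y_0$. Up to errors $O(e^{-N/2})$,
$$e_1=y_0/B'(y_0),\qquad e_0=(J-y_0)/B'(y_0).$$
Without the errors this map has the inverse $y_0=(1+e_1)/e_0-1$, $J=y_0(1+e_0/e_1)$. The inverse sends
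\begin{align}\label{e:lattice}
(e_1,e_0)=\Big(\frac1k,\ 1-\frac1n+\frac1k\Big)
\end{align}
to $y_0=1/(ne_0)$, $J=N+y_0$. By Brouwer degree we can therefore arrange \eqref{e:lattice} exactly.

Now $2\pi E_1$ is a primitive lattice vector. The usual boundary conditions for toric K\"ahler metrics \cite{ACGT} show that $\cO$ is smooth except at $\xi=0$, $y=y_1$. There we use the action-angle chart
$$|z_1|^2=\frac{4(\xi+y_1)(y_1-y)}{|B'(y_1)|},\quad|z_2|^2=\frac{4\xi y}J,\quad\partial_{\arg z_1}=E_1,\quad\partial_{\arg z_2}=-E_0.$$
By \eqref{e:lattice} the orbifold group is $\Gamma$. For $\gamma=0$ these formulas give the Gaussian soliton. On compact sets of the chart, $\gamma e^{-y}$ and its derivatives are $O(Ne^{-N})$, and the change of variables costs only powers of $N$. Completeness follows from $|\nabla s|^2\le J+s$.

(2) Put $\xi=y_0\lambda^2$ and $y=y_0(1+\mu^2)$, and let $\varphi_0,\varphi_+$ be the angles dual to $E_0,E_+$. With $S=1+\lambda^2+\mu^2$, the rescaled metrics converge to
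$$S(d\lambda^2+d\mu^2)+\frac{\lambda^2\big((1+\mu^2)d\varphi_0+\mu^2d\varphi_+\big)^2+\mu^2\big(\lambda^2d\varphi_0+(1+\lambda^2)d\varphi_+\big)^2}S.$$
This is Taub-NUT, with $x=(\lambda\mu e^{i(\varphi_0+\varphi_+)},\frac12(\lambda^2-\mu^2))$. The group $G$ contains $\exp(2\pi E_0/N)$ and the flow of
\begin{align}\label{e:weights}
\partial_\tau=kE_+-(k-N)E_0.
\end{align}
These become dense in the torus.

(3) The first bound follows from $|\nabla s|^2\le J+s$ and $\langle\nabla f,\nabla s\rangle=(A-B)/s=s+O(J)$. It says that $(1-t)\rho^2\circ\phi_{-\log(1-t)}$, which plays the role of $\rho^2$ for $g(t)$, has bounded time derivative. So the bounds $|\Rm|+n|\Ric|\le C\rho^{-2}$ persist on backward parabolic neighborhoods of size $c\rho$. Now use Shi's estimates, and interior estimates for the linear heat equation satisfied by $\Ric$.
\end{proof}

\subsection{Approximate solitons}
In this subsection we replace the singular point by a smooth piece. The construction depends on three parameters
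\begin{align}\label{e:box}
1\le k\ell^2\le3,\qquad|b|\le1,\qquad|t|\le nk^{-7/4},
\end{align}
and all estimates are uniform in them.

\subsubsection{The ring}
Let $q_j=(\cos\frac{2\pi j}N,\sin\frac{2\pi j}N,0)$ for $0\le j<N$, and put
$$V=\frac1{2N}\sum_j\frac1{|x-q_j|},\qquad f_Y=\frac1{2N}\sum_j|x-q_j|.$$
With $\tau$ of period $2\pi/N$, the Gibbons-Hawking metric $g_Y$ is smooth and complete \cite{GH1}. Identify its end with that of $\dC^2/\mathbb Z_N$, using $x=(z_1z_2,\frac12(|z_1|^2-|z_2|^2))$ and the radial gauge at infinity. Since $\sum q_j=0$,
$$g_Y=|dz|^2+O(|z|^{-4}),\qquad f_Y=|z|^2/4+O(|z|^{-2}).$$
The action of $G$ extends from the end. The generator of $\Gamma$ rotates $\dR^3$ by $2\pi/n$ and translates the fibers over the $x_3$-axis by $2\pi/k$. So it generates a free action of $\mathbb Z_n$. Let $Y$ be the quotient. On invariant functions its volume form is $\frac{2\pi}kV\,dx$.

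We have $\Delta f_Y=2$. Put $\kappa_Y=\nabla^2f_Y-\frac12g_Y$. Bochner's formula gives $|\kappa_Y|^2=\frac12\Delta(|\nabla f_Y|^2-f_Y)$. Expanding at infinity, we find $|\nabla f_Y|^2-f_Y=-\frac1{2|x|}+O(|x|^{-2})$. Thus
\begin{align}\label{e:norm}
\int_Y|\kappa_Y|^2=\frac{2\pi^2}k,\qquad|\kappa_Y|\le C|x|^{-2}\ \text{ for }|x|\ge2.
\end{align}

\subsubsection{The Kerr piece}
Near $o=(0,0,b)$ use the radial gauge for $\vartheta$ and the coordinates $u=\sqrt{V(o)}\,(x-o)$, $T=\tau/\sqrt{V(o)}$. Then $g_Y=g_E+O(|u|)$, where $g_E=du^2+dT^2$. The identification is $(T,\varphi)\sim(T+\cT,\varphi+2\pi/n)$, with
\begin{align}\label{e:T}
\cT^2=\frac{4\pi^2}{k^2V(o)}=\frac{8\pi^2\sqrt{1+b^2}}{k^2}.
\end{align}
Choose $m$ and $e$ so that this is \eqref{e:kerrid}. Then $e/m\to0$ and $8\pi m/\cT\to1$, so $m\asymp1/k$. On $10m\le|u|\le\frac15$ set
$$\hat g=g_E+\big(1-\chi(|u|/10m)\big)(g_Y-g_E)+\chi(10|u|)(g_\cK-g_E).$$
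Continue $\hat g$ by the Kerr manifold inside and by $Y$ outside. Put $\hat X=(1-\chi(|u|/10m))\nabla^{g_Y}f_Y$.

\subsubsection{The manifold}
Identify $\ell z$ on the end of $Y$ with $\sqrt{1+t}\,z$ in the chart of $\cO$, and let $r$ be the norm of this coordinate. Gluing along $1\le r\le2$ gives a smooth manifold $M$ with
$$g_0=\chi(r)\ell^2\hat g+(1-\chi(r))(1+t)g_\cO,\qquad X=\chi(r)\hat X+(1-\chi(r))\nabla^{g_\cO}f.$$
Let $M_1$ be the region $|x|\le10$, including the Kerr piece. Let $M_2$ be the neck $|x|\ge10$, $r\le2$, and let $M_3$ be the rest. Put
$$\sigma=\min_j|x-q_j|+\frac1{N\log N},\qquad\bar\sigma=\min\{1,\sigma\},\qquad\bar u=\min\{1,|u|\},$$
with $\sigma=1$ on $M_3$ and on $\{|u|\le10m\}$. Define a scale $\rho$ and a weight $w$ by
\begin{align*}
\rho&=\ell\,\bar u\,\sigma\sqrt{\log(2+1/\sigma)},&w&=1&&\text{on }M_1,\\
\rho&=r,&w&=(\ell/r)^{3/2}&&\text{on }M_2,\\
\rho&=s/\sqrt{J(1+s)},&w&=\ell^{3/2}&&\text{on }M_3.
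\end{align*}
These match up to bounded factors on the common boundaries. Let $M'=M_1\cup M_2\cup\{f\le20\}$.

\begin{lemma}\label{l:lim}
We have $|\nabla^j\Rm|\le C_j\rho^{-2-j}$. Given points of $M'$ with $n\to\infty$, rescale $g_0$ by the value of $\rho^{-2}$ there. A subsequence converges smoothly on local covers, up to scale, to one of the following.
\begin{enumerate}
\item[(i)] If $r\asymp1$: the Gaussian soliton on $\dC^2\setminus\{0\}$.
\item[(ii)] If $\ell\ll r\ll1$: flat $\dC^2\setminus\{0\}$.
\item[(iii)] If $\sigma\asymp\bar u\asymp1$: the Gibbons-Hawking metric over $\dR^3\setminus(S^1\cup\{o\})$ of the potential $V_\infty$ of the uniform unit circle $S^1$.
\item[(iv)] If $m\ll|u|\ll1$ or $(N\log N)^{-1}\ll\sigma\ll1$: flat $(\dR^3\setminus\Sigma)\times\dR$, where $\Sigma$ is a point, a periodic sequence on a line, or a line.
\item[(v)] If $|u|\asymp m$: Schwarzschild.
\item[(vi)] If $\sigma\asymp(N\log N)^{-1}$: Taub-NUT.
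\end{enumerate}
\end{lemma}

\begin{proof}
Only the region near the circle needs comment. Let $q_j$ be the nearest center, and put $d=|x-q_j|+1/N$. Comparing the sum with an integral gives
$$V=\frac1{2N|x-q_j|}+V_j,\qquad V_j=\frac1{2\pi}\log\frac1d+O(1),\qquad|\partial^iV_j|\le C_id^{-i}\quad(i\ge1).$$
As $\sigma\to0$, the function $V_j$ becomes constant relative to its size on the scale $\sigma$. The pole is comparable to $V_j$ in case (vi) and negligible in case (iv).
\end{proof}

Near the circle, $f_Y$ and $x_3$ vary by $O(\sigma)$ on $g_Y$-balls of radius $c\hat\rho$, where $\hat\rho=\rho/\ell$. Elliptic estimates give, in the metric $g_Y$ and with the corresponding bounds on derivatives,
\begin{align}\label{e:hess}
\hat\rho|\nabla f_Y|+\hat\rho^2(1+|\kappa_Y|)\le C\sigma,\qquad|\kappa_Y|+|\nabla^2x_3|\le C/\bar\sigma.
\end{align}

Let $|h|_{j}(q)$ denote the scale invariant $C^{j,1/2}$ norm of $\exp_q^*h$ on the ball of radius $c\rho(q)$. Define
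$$\|h\|=\sup_M\frac{|h|_2}w,\qquad\|F\|_*=\sup_M\frac{\rho^2|F|_0}{w\bar\sigma}.$$
With the DeTurck field $W^l=g^{ij}(\Gamma(g)-\Gamma(g_0))^l_{ij}$, put
$$\cE(g)=\Ric(g)+\tfrac12\cL_{X-W}g-\tfrac12g.$$
Then $\cE(g_0+h)=\cE(g_0)-\frac12Ph+Q(h)$. Here $Ph=\Delta_Lh-\cL_Xh+h$, with $\Delta_L$ the Lichnerowicz Laplacian of $g_0$. The remainder $Q(h)$ has the form $h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$ and does not involve $X$. Since $\bar\sigma\ge(N\log N)^{-1}$, for small $h,h'$ we have
\begin{align}\label{e:Q}
\|Q(h)-Q(h')\|_*\le CN\log N\,(\|h\|+\|h'\|)\,\|h-h'\|.
\end{align}

\begin{lemma}\label{l:err}
$\|\cE(g_0)\|_*\le C/k$, and $\cE(g_0)=-t\,\Ric$ on $M_3$.
\end{lemma}

\begin{proof}
On $M_3$ the identity is the soliton equation, and the bound follows from Lemma \ref{l:O}(3) and \eqref{e:box}. On $1\le r\le2$ the error is $O(\ell^4)$. On $r\le1$,
\begin{align}\label{e:E0}
\cE(g_0)=\Ric(\hat g)+\tfrac12\ell^2(\cL_{\hat X}\hat g-\hat g).
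\end{align}
This equals $\ell^2\kappa_Y$ where $\hat g=g_Y$, and there we use \eqref{e:norm} and \eqref{e:hess}. On $|u|\le\frac15$, both $g_Y=g_E+O(|u|)$ and $g_\cK=g_E+O(m/|u|)$ are Ricci flat. So only cross terms and cutoff terms contribute to $\Ric(\hat g)$, which is $O(m|u|^{-2})$. The second term of \eqref{e:E0} is $O(\ell^2(1+m|u|^{-2}))$.
\end{proof}

\subsection{Linear estimates}
In this subsection we invert $P$ up to six directions. Let $\kappa_\cK=\nabla^2u_3$ in the metric $g_\cK$, and let $Z=\chi(|x|/5)\nabla^{g_Y}x_3$. Put
\begin{gather*}
\zeta_1=\chi_*(|x|)\kappa_Y,\qquad\zeta_2=m^{-1}\chi(|u|/5m)\kappa_\cK,\qquad\zeta_3=n\ell^{3/2}\chi(s/2y_0)\Ric,\\
X_{3+j}=\ell^{3/2}\chi_*(r)\nabla|z_j|^2\quad(j=1,2),\qquad X_6=\ell^{-2}\Delta_{g_Y}Z,
\end{gather*}
where $z$ is the chart of $\cO$. The field $X_6$ is supported in $5\le|x|\le10$. Let $\zeta_i=\cL_{X_i}g_0$ for $i=4,5,6$. Then $\|\zeta_i\|_*\le C$ for all $i$. Call a $G$-invariant tensor $h$ \emph{admissible} if it is $L^2$-orthogonal to the six tensors
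$$\zeta_2,\quad\zeta_3,\quad\chi_*(r)\nabla^2|z_j|^2\ \ (j=1,2),\quad\chi(N\log N\,|x-q_0|)\nabla^2x_j\ \ (j=1,3).$$

\begin{proposition}\label{p:lin}
Let $\eta>0$ and let $n$ be large. For each $G$-invariant $F$ with $\|F\|_*<\infty$ there are unique $c\in\dR^6$ and admissible $h$ with $\|h\|<\infty$ such that
\begin{align}\label{e:lin}
Ph+\sum c_i\zeta_i=F.
\end{align}
They satisfy $\|h\|+|c|\le k^\eta\|F\|_*$.
\end{proposition}

The proof uses an auxiliary weight $w_\delta$, where $0<\delta\le\frac1{10}$. Put $w_\delta=(\bar u\sigma)^{-\delta}$ on $M_1$ and $w_\delta=w$ on $M_2$. On $M_3$ it is given by the next lemma.

\begin{lemma}\label{l:bar}
There is a function $w_\delta$ on $M_3$, with $c_\delta w\le w_\delta\le C_\delta k^{C\delta}w$, such that
$$(\Delta_{g_0}-X)w_\delta\le-c_\delta\rho^{-2}w_\delta\quad\text{on }\{f\ge20\}.$$
It is comparable to $\ell^{3/2}f^\delta$ on $\{f\le J/2\}$, and to a constant times $s^{-\delta}$ on $\{s\le1\}$, with constants independent of $n$.
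\end{lemma}

\begin{proof}
Let $\Psi(1)=1$ and $(\log\Psi)'=\psi$, where $\psi(f)=\delta Jf^{-1}(1+(f-J)^2)^{-1/2}$. Then $\Psi\le CJ^{C\delta}$. For $f\ge1$ we have $\psi\le2\delta$ and $\psi'\le\psi/2$. Also $|f-J|\le s$. So for $f\ge20$,
$$\frac{\Delta_f\Psi(f)}{\Psi(f)}\le\psi\big(2-f+(\tfrac12+2\delta)f\big)\le-\frac{\psi f}5\le-\frac{\delta J}{5(1+s)}.$$
For $s\le\frac1{10}$ we have $s\Delta_fs=A'+B'-A+B\ge1.8J$ and $|\nabla s|^2\le1.01J$. Hence $\Delta_fs^{-\delta}\le-\frac\delta2Js^{-2-\delta}$ there. Take
$$w_\delta=\ell^{3/2}\big(\Psi(f)+c\,\Psi(J)\chi(20s)s^{-\delta}\big),$$
with $c=c(\delta)$ so small that the first term absorbs the cutoff error. The factor $1+t$ in $g_0$ changes the Laplacian terms only by a relative error $o(1)$.
\end{proof}

We also need to compare $P$ with the operator $L_Y$ of $g_Y$. Let
$$\psi_Y=(1-\chi(k^{1/2}|u|))\,\chi(k^{-1/2}|x|).$$
This function has compact support in $Y$, and $r\to0$ on its support.

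\begin{lemma}\label{l:comp}
Let $0\le\delta\le\frac1{10}$, with $w_0=w$, and suppose $|h|_2\le w_\delta$ on $M_1\cup M_2$. Put $\hat h=\ell^{-2}h$ and $\mathcal R=L_Y(\psi_Y\hat h)-\psi_YPh$. Then, with norms taken in $g_Y$,
$$\int|\mathcal R|\frac{w_\delta}{\bar\sigma}V\,dx\le Ck^{-1/4},\qquad\int\psi_Y|F|\frac{w_\delta}{\bar\sigma}V\,dx\le Ck^\delta\log k\,\|F\|_*.$$
\end{lemma}

\begin{proof}
Near the circle, $\int\hat\rho^{-2}V\,dx\le C\log N$ and $w_\delta\le k^\delta$. For large $|x|$ we have $w_\delta\asymp|x|^{-3/4}$ and $\hat\rho^2\asymp V^{-1}\asymp|x|$. This gives the second bound. By \eqref{e:kerr} and \eqref{e:hess},
$$|\mathcal R|\le Cw_\delta\hat\rho^{-2}\big(\mathbf 1_{\operatorname{supp}d\psi_Y}+m|u|^{-1}\mathbf 1_{|u|\le1/5}+\ell^2\sigma\big).$$
The inner cutoff contributes $O(k^{-1/2+\delta})$ and the outer one $O(k^{-1/4})$. The other two terms contribute $O(k^{-3/4})$.
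\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lin}]
Let $h$ be an admissible solution of \eqref{e:lin}. We assume that either $h$ is bounded on $M$, or $h$ has zero boundary values on a domain $\{f\le\Lambda\}\cup M'$ with $\Lambda\ge10J$. Put $\lambda_i=\sup_{\operatorname{supp}\zeta_i}w_\delta/w$. We claim that for large $n$,
\begin{align}\label{e:C0}
\sup\frac{|h|}{w_\delta}+\sum\frac{|c_i|}{\lambda_i}\le k^{2\delta}\|F\|_*.
\end{align}
Otherwise there is a sequence with $n\to\infty$ along which the left side is $1$ and $\|F\|_*\le k^{-2\delta}$.

On $M'$ and on $\{s\le1\}$ we have $\rho|X|\le C$, so elliptic estimates give $|h|_2\le Cw_\delta$ there. In each limit of Lemmas \ref{l:O}(2) and \ref{l:lim}, we divide $h$ by the value of $w_\delta$ at the base point and pass to a limit. The source $F$ disappears. The operator $P$ becomes $\Delta_f$ in case (i), and $L$ in all other cases. We show that all these limits vanish, and that $c_i/\lambda_i\to0$.

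\medskip\noindent\emph{Step 1: the small bubbles.}
On Schwarzschild the limit is $O(|u|^{-\delta})$, and it solves $Lh=c\,\chi\kappa_\cK$, where $c$ is proportional to $\lim c_2/\lambda_2$. Pairing with $\kappa_\cK=O(|u|^{-2})$ gives $c=0$. The limit of $G$ contains the torus and $\iota$. So Lemma \ref{l:ker}(2) and admissibility give $h=0$.

At $q_\infty$, recall that $(\Delta_f+2\Rm)\Ric=\Ric$. By \eqref{e:curv}, $n\Ric$ converges to a nonzero, torus invariant, quadratically decaying element of $\ker L$. By Lemma \ref{l:ker}(1) it spans the torus invariant decaying kernel. The same argument gives $c_3/\lambda_3\to0$ and $h=0$.

At the center $q_0$ the limit is a combination of the $\nabla^2x_j$. Invariance under $\iota$ excludes $j=2$, and admissibility excludes $j=1,3$. The other centers follow by symmetry.

\medskip\noindent\emph{Step 2: the Gaussian region.}
In case (i) the limit is $O(r^{-3/2})$ at $0$, so it extends smoothly. It grows at most polynomially and solves
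$$\Delta_fh=\sum_{j=1}^2c'_j\cL_{\chi_*\nabla|z_j|^2}g,$$
with $c'_j$ proportional to $\lim c_{3+j}/\lambda_{3+j}$. Pair this with the constant tensor $\nabla^2|z_j|^2$ in $L^2(e^{-f})$. We get $c'_j\int\chi_*|z_j|^2e^{-f}=0$. So $\Delta_fh=0$ and $h$ is constant. By symmetry it is a combination of the $\nabla^2|z_j|^2$, and admissibility gives $h=0$.

\medskip\noindent\emph{Step 3: the ring.}
On $\operatorname{supp}\psi_Y$ only $\zeta_1$ and $\zeta_6=L_Y(\cL_Zg_Y)$ occur. So the compactly supported tensor $H=\psi_Y\hat h+c_6\cL_Zg_Y$ satisfies
$$L_YH=\psi_YF+\mathcal R-c_1\zeta_1.$$
Both $|H|$ and $|\kappa_Y|$ are at most $Cw_\delta/\bar\sigma$.

The integral $\int\langle\zeta_1,\kappa_Y\rangle V\,dx$ is bounded below. Indeed, the limit of $\kappa_Y$ is analytic, and it is nonzero by the expansion before \eqref{e:norm}. Pairing with $\kappa_Y$ and using Lemma \ref{l:comp} gives $c_1\to0$. Pairing with $H$ then gives $\int\langle L_YH,H\rangle V\,dx\to0$.

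Pass to the limit (iii). It decays like $|x|^{-3/4}$. By \eqref{e:pos} and \eqref{e:closed}, the limit of $H$ has zero trace, and its components satisfy
$$d\alpha_j=0,\qquad\dv(V_\infty^2\alpha_j)=0.$$
The flux of $V_\infty^2\alpha_3$ through large spheres tends to zero. Near $S^1$ and $o$ we have $H=\hat h+2c_6\nabla^2x_3$, where $\hat h$ blows up at most like the distance to the power $-\delta$. So $\hat h$ carries no flux through small tubes and spheres. The flux of $\nabla^2x_3$ is a nonzero multiple of the total charge of $V_\infty$. Hence $\lim c_6=0$.

Now $\alpha_j$ has no period around $S^1$. So $\alpha_j=d\phi$, with $\phi$ bounded near $S^1\cup\{o\}$ and $\phi=O(|x|^{1/4})$ at infinity. Multiply $\dv(V_\infty^2d\phi)=0$ by $\phi$ and integrate. All boundary terms tend to zero, so $\alpha_j=0$.

\medskip\noindent\emph{Step 4: the necks.}
In cases (ii) and (iv) the components of the limit are harmonic. In case (ii) they are $O(|z|^{-3/2})$ at zero and at infinity, so they vanish. In case (iv) they are functions on $\dR^3\setminus\Sigma$, bounded by $C\operatorname{dist}(\cdot,\Sigma)^{-\delta}$. By the rotational symmetry they are invariant under the translations preserving $\Sigma$. If $\Sigma$ is discrete, the singularities are removable. If $\Sigma$ is a line, we obtain decaying harmonic functions on $\dR^2\setminus\{0\}$ with at most a logarithmic singularity. In each case they vanish. Hence $\sup_{M'}|h|/w_\delta\to0$.

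\medskip\noindent\emph{Step 5: the far region.}
Let $D=\{f\ge20,\ s\ge L_0y_0\}$. On $D$ we have $Ph=\Delta h-\nabla_Xh+O(|\Rm|)h$. By \eqref{e:curv}, $\rho^2|\Rm|\le C(L_0^{-1}+n^{-1})$ there. Put $S=\sup_D|h|/w_\delta$. For $L_0=L_0(\delta)$ large, Kato's inequality gives
$$(\Delta-X)|h|\ge-c_\delta\big(\tfrac12S+o(1)\big)\rho^{-2}w_\delta.$$
By Steps 1 and 2, $|h|/w_\delta\to0$ on $\partial D$ and on $\{s\le L_0y_0\}$. Use Lemma \ref{l:bar} and the maximum principle. At infinity we add an arbitrarily small multiple of the supersolution $\log f$. This gives $S\le\frac12S+o(1)$, a contradiction. So \eqref{e:C0} holds.

\medskip\noindent\emph{Step 6: conclusion.}
On the bounded domains, \eqref{e:lin} together with the six constraints is a Fredholm problem of index zero. By \eqref{e:C0} it is uniquely solvable. Let $\Lambda\to\infty$. We obtain a unique bounded solution on $M$, with $\sup|h|/w+|c|\le C_\delta k^{C\delta}\|F\|_*$.

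It remains to bound $|h|_2$ on $\{f\ge20\}$, where $\rho|X|$ may be large. For $\tau\ge0$ let $\Phi_\tau$ be the flow of $-X$ at time $\log(1+\tau)$. Put $g_\tau=(1+\tau)\Phi_\tau^*g_0$ and $h_\tau=(1+\tau)\Phi_\tau^*h$. Then
$$(\partial_\tau+\Delta_{L,g_\tau})h_\tau=\Phi_\tau^*(Ph).$$
Consider $B_{c\rho(q)}(q)\times[0,c\rho(q)^2]$. Its image under $\Phi$ stays in $M_3$, where $w$ is constant. By Lemma \ref{l:O}(3), the metrics $g_\tau$ are uniformly equivalent there at the scale $\rho(q)$, together with their derivatives. The parabolic Schauder estimate of \cite{Br} needs only spatial H\"older bounds on the data. It gives $|h|_2\le C_\delta k^{C\delta}\|F\|_*w$. Finally take $\delta$ small in terms of $\eta$.
\end{proof}

\subsection{Balancing}
In this subsection we solve the soliton equation. Choose $\eta$ with $k^\eta=n^{1/10}$, and consider
\begin{align}\label{e:non}
2\cE(g_0+h)=\sum_{i=1}^3c_i\zeta_i+\sum_{i=4}^6c_i\cL_{X_i}(g_0+h).
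\end{align}
This is \eqref{e:lin} with $F=2\cE(g_0)+2Q(h)-\sum_{i\ge4}c_i\cL_{X_i}h$. We have $k^{2\eta-1}N\log N\to0$. So \eqref{e:Q}, Lemma \ref{l:err} and the contraction principle give a solution with $h$ admissible and
\begin{align}\label{e:size}
\|h\|+|c|\le Cn^{1/10}k^{-1},\qquad\|Q(h)\|_*\le Cn^{-4/5}k^{-1}\log N.
\end{align}
It is unique among solutions obeying the first bound. The data depend continuously on $(\ell,b,t)$. So uniqueness and the Arzel\`a-Ascoli theorem show that $c$ does too.

\begin{proposition}\label{p:bal}
Up to positive factors, and uniformly on the box \eqref{e:box},
$$c_1=k\ell^2-\frac2{\sqrt{1+b^2}}+o(1),\qquad c_2=-b+o(1),\qquad c_3=-\frac{k^{7/4}t}n+o(1).$$
\end{proposition}

\begin{proof}
In each case we pair $\frac12\sum c_i\zeta_i=\cE(g_0)-\frac12Ph+Q(h)-\frac12\sum_{i\ge4}c_i\cL_{X_i}h$ with an approximate kernel element.

\medskip\noindent\emph{The coefficient $c_1$.}
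Pair with $\psi_Y\kappa_Y$ in $g_Y$. The term $\zeta_6$ drops out because $\dv\kappa_Y=0$. By Lemma \ref{l:comp} with $\delta=0$ and \eqref{e:size}, the terms containing $h$ contribute $o(k^{-2})$. By \eqref{e:norm}, the second term of \eqref{e:E0} contributes $2\pi^2\ell^2/k+o(k^{-2})$.

On the support of $\psi_Y$ we have $\hat g=g_Y+H$, with $H=\chi(10|u|)(g_\cK-g_E)$. So $\Ric(\hat g)=\Ric'(H)+O(m^2|u|^{-4})$, and the remainder contributes $o(m\cT)$. By \eqref{e:green}, the linear part is an average of boundary terms at $|u|\asymp k^{-1/2}$, with $\nu=-\partial_{|u|}$.

The leading term $2m|u|^{-1}(du^2-dT^2)$ of $H$ is annihilated by the Euclidean operator $\mathcal B$. So only $-\frac12\langle\nabla_\nu H,\kappa_Y\rangle$ matters. As $\kappa_Y$ is trace-free, this gives $8\pi m\cT\kappa_Y(\partial_T,\partial_T)|_o+o(m\cT)$. On the axis, $f_Y=\frac12\sqrt{1+x_3^2}$ and $V=\frac1{4f_Y}$. Hence
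$$\kappa_Y(\partial_T,\partial_T)|_o=-\frac{f_Y'V'}{2V^2}-\frac12=-\frac1{2(1+b^2)}.$$
By $8\pi m/\cT\to1$ and \eqref{e:T}, the total is
$$\frac{2\pi^2}{k^2}\Big(k\ell^2-\frac2{\sqrt{1+b^2}}+o(1)\Big).$$

\medskip\noindent\emph{The coefficient $c_2$.}
Pair with $\chi(k^{1/2}|u|)\kappa_\cK$ in $g_\cK$. Here $|\kappa_\cK|\le Cm|u|^{-2}$ and $L\kappa_\cK=0$. On the support, $Ph$ differs from $L\hat h$ by $O(\|h\|/|u|)$. So $Ph$ contributes $O(m\cT k^{1/2}\|h\|)$, the main part coming from the cutoff. The term $Q(h)$ contributes $O(\cT\|h\|^2)$, and the second term of \eqref{e:E0} contributes $O(\ell^2m\cT)$. All these are $o(m\cT)$.

Now write $\hat g=g_\cK+H$ with $H=O(|u|)$. Then $\Ric(\hat g)=\Ric'(H)+O(1)$, and the remainder again contributes $o(m\cT)$. Put $\beta=\partial_{u_3}\log V(o)$, which is a positive multiple of $-b$. For $|u|\ge20m$ and some constant $\beta'$,
$$H=\beta u_3(du^2-dT^2)+\beta'\,dT\,(u_1du_2-u_2du_1)+O(|u|^2).$$
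The linear part is annihilated by the Euclidean $\mathcal B$. By \eqref{e:kerr}, the leading part of $\kappa_\cK$ is trace-free and homogeneous of degree $-2$. It has no $dT\,du_j$ component, and $\kappa_\cK(\partial_T,\partial_T)=mu_3|u|^{-3}$. So the boundary term in \eqref{e:green} is, up to $o(m\cT)$,
$$-\frac3{2|u|}\oint\langle H,\kappa_\cK\rangle=\frac3{|u|}\oint\frac{m\beta u_3^2}{|u|^3}=4\pi m\cT\beta.$$

\medskip\noindent\emph{The coefficient $c_3$.}
Use the metric $Jy_0^{-2}g_0$, and put $\tilde s=s/y_0$ and $\kappa=n\Ric$. For $s\le1$ the regularity scale is comparable to $\tilde s$, and $|\kappa|\asymp\tilde s^{-2}$. Functions of $\tilde s$ are integrated against a measure at most $C\tilde s^2d\tilde s$. Pair with $\chi(n^{1/2}s)\kappa$.

Since $\cE(g_0)=-\frac tn\kappa$, this term contributes $-t/n$ times a number comparable to $1$. The operator $P$ differs from $\Delta+2\Rm$ by terms of relative size $O(s)$. Also $(\Delta+2\Rm)\kappa=O(s\tilde s^{-4})$, by the equation for $\Ric$. So after integration by parts, $Ph$ contributes $O(n^{-1/2}\ell^{3/2}\|h\|)=o(k^{-7/4})$. The term $Q(h)$ contributes $O(\ell^3\|h\|^2)$, which is smaller.
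\end{proof}

Since $\sqrt2\le2/\sqrt{1+b^2}\le2$, each of $c_1,c_2,c_3$ has opposite signs on the corresponding pair of faces of \eqref{e:box}. By the Poincar\'e-Miranda theorem, all three vanish at some point of the box. There \eqref{e:non} says that $g=g_0+h$ satisfies
$$\Ric+\tfrac12\cL_{X'}g=\tfrac12g,\qquad X'=X-W-c_4X_4-c_5X_5-c_6X_6.$$
The metric $g$ is smooth by elliptic regularity. It is complete and has bounded curvature. The field $X'$ grows at most linearly, so it is complete. By Theorem \ref{t:Na}, $(M,g)$ is a shrinker. By averaging over $G$, we may take its potential $f_g$ to be $G$-invariant.

\subsection{Proving Theorem \ref{t:ex}}
By \eqref{e:box} and \eqref{e:size}, on $M_3$ we have
\begin{align}\label{e:close}
|g-g_\cO|+\rho^2|\Rm_g-\Rm_{g_\cO}|\le Ck^{-3/2}.
\end{align}
Let $S$ satisfy $n\le S\le4\sqrt J$. Let $x$ be a point with $\xi=S$ and $y=y_0$, and put $r=S/(4\sqrt J)\le1$. Since $|\nabla s|^2\le J+s$, we have $s\asymp S$ and $\rho^2\asymp S/J$ on $B_r(x)$. By \eqref{e:R} and \eqref{e:close},
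\begin{align}\label{e:fin1}
R_g(x)\asymp\frac J{nS},\qquad r^2R_g(x)\asymp\frac Sn.
\end{align}

The volume form of $g_\cO$ is $s\,d\xi\,dy\,dt_1dt_2$. The $(t_1,t_2)$-torus has area $16\pi^2y_0/(JB'(y_0))\asymp1/(nJ^2)$. By \eqref{e:curv} and \eqref{e:close},
\begin{align}\label{e:fin2}
\int_{B_r(x)}|\Rm_g|^2\le\frac C{nJ^2}\int_0^{2S}\!\!\int_0^{2S}\frac{J^2}S\big(n^{-2}e^{-2y}+k^{-3}\big)\,d\xi\,dy\le\frac C{n^3}.
\end{align}
For $\xi\asymp S$ and $y\le S$ we have $|E_0|^2+|E_+|^2\le CSy/J$ and $B\ge cJ(y-y_0)$. So, for a small constant $c$, the ball contains all orbits with $|\xi-S|\le cS$ and $y\le cS$. This gives
\begin{align}\label{e:fin3}
\Vol(B_r(x))\ge\frac{cS^3}{nJ^2}.
\end{align}

For part (2) take $S=n^{3/2}$. Then $r\to0$, because $a\ge4$. The energy is $O(n^{-3})$, the scale invariant average energy is $O(n^{-1/2})$, and $r^2R_g(x)\asymp n^{1/2}$.

For part (1) take $S=4\sqrt J$, so that $r=1$. Then $R_g(x)\asymp\sqrt N/n$ and $\Vol(B_1(x))^{-1}\le Cn\sqrt N$. By \eqref{e:weights}, $q_\infty$ is an isolated zero of a Killing field preserving $f_g$. So it is a critical point, and $f_g(q_\infty)=R_g(q_\infty)\le2J$. Also $d(q_\infty,x)\le C$. Thus \eqref{e:f} gives $d(p,x)\le C\sqrt N$. Finally,
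$$\frac{\sqrt N}n=\big(n\sqrt N\big)^{\frac{a-2}{a+2}},$$
and we choose $a$ with $\frac{a-2}{a+2}>\theta$.\qed

\section{Further discussions}\label{s:disc}
Theorems \ref{t:reg} and \ref{t:ex} show that a loss is unavoidable and that it is polynomial. They do not determine the optimal powers. On unit balls, the best exponent of $d(p,x)$ lies in $[1,2]$, and the best exponent of $1/v$ lies in $[1,52]$. We have not tried to optimize $52$. We do not know whether \eqref{e:reg} holds with $Cr^{-2}\min\{1+r\,d(p,x),\,v^{-1}\}$ on the right. Our examples show that these would be the best possible exponents.

\end{document}
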